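\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\newcommand{\K}{k}
\newcommand{\free}[1]{\K\langle #1\rangle}
\newcommand{\bL}{\underline{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dom}{\operatorname{dom}}

\title[Matrix identities and noncommutative circuits]{Matrix identities and noncommutative circuits in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over an infinite field of positive characteristic, every nonzero identity of the $n\times n$ matrices of degree polynomial in $n$ requires noncommutative circuits of size $2^{n^{\Omega(1)}}$. No restriction is placed on the circuits. In particular, no family of such identities lies in the noncommutative class $\mathsf{VP}$. We also show that circuits of size and degree at most $s$ may be tested for zero on matrices of dimension $s^{o(1)}$.
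\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

Let $\K$ be an infinite field and $X$ a finite set of variables. A nonzero element of $\K[X]$ never vanishes on all of $\K^X$. For the free algebra $\free{X}$, the natural test points are tuples of matrices, and here no fixed dimension is enough. For instance,
\[
(xy-yx)^2z-z(xy-yx)^2=0
\]
holds for all $2\times2$ matrices $x,y,z$. A polynomial vanishing on all tuples from $M_n(\K)$ is called an \emph{identity} of $M_n(\K)$. By the theorem of Amitsur and Levitzki \cite{AL}, the least degree of a nonzero identity is $2n$, and it is attained by
\begin{equation}\label{eq: standard}
\sum_{\pi\in S_{2n}}\operatorname{sgn}(\pi)\,x_{\pi(1)}\dotsb x_{\pi(2n)}.
\end{equation}
Dynamic programming computes \eqref{eq: standard} with $2^{O(n)}$ arithmetic operations. This paper concerns the following question.
\begin{center}
\emph{Does $M_n(\K)$ have a nonzero identity whose degree\\ and circuit size are both polynomial in $n$?}
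\end{center}

Questions of this kind go back to Bogdanov and Wee \cite{BW}. They tested circuits of degree $d$ for zero on matrices of dimension $\lfloor d/2\rfloor+1$, and they conjectured that identities of $M_n(\K)$ require algebraic branching programs of size $2^{\Omega(n)}$. The superpolynomial lower bounds we know of that apply to \emph{all} identities concern restricted models. Arvind, Joglekar, Mukhopadhyay and Raja \cite{AJMR} showed that an identity has exponentially many monomials. Lakhani and Saxena \cite{LS} proved an exponential bound for homogeneous circuits of constant depth. For general circuits, exponential lower bounds have recently been obtained for \emph{particular} polynomials, such as the determinant, by Raz \cite{Raz} and independently by Liu and by Sra (see the account in \cite{Raz}). These answer a question of Nisan \cite{Nis}, and they rest on the Euclidean pricing theorem of OpenAI, which we recall in Section~\ref{sec: prices}.

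We answer the question above in the negative for every infinite field of positive characteristic. Our main result (Theorem~\ref{th: main} of Section~\ref{sec: identities}) bounds $n$ in terms of the size and degree of any nonzero identity. It implies that \emph{an identity of degree $n^{O(1)}$ requires circuits of size $2^{n^{\Omega(1)}}$.} It also lowers the dimension in the Bogdanov--Wee test from linear to subpolynomial, for circuits whose size and degree are polynomially related.

The characteristic enters through a simple phenomenon. In characteristic $2$, put
\[
x=\begin{pmatrix}\alpha&0\\ \eps&\alpha\end{pmatrix}
\quad\hbox{and}\quad
y=\begin{pmatrix}\beta&\eps\\ 0&\beta\end{pmatrix},
\quad\hbox{so that}\quad
yx-xy=\begin{pmatrix}\eps^2&0\\0&\eps^2\end{pmatrix}.
\]
These matrices do not commute, yet every nonzero value of a polynomial at $(x,y)$ has a scalar matrix as its lowest coefficient in $\eps$. This allows us to use the same space twice: once to evaluate short factors of words, and once more to keep track of the order of those factors. In this way we pass from degree $d$ to degree $\sqrt d$.

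The scalars so obtained may cancel one another, and to prevent this we need several independent copies of the parameters $\alpha,\beta$. Bounding the number of copies is a coloring problem, which we solve in Section~\ref{sec: colorings} (Theorem~\ref{th: coloring}). That result holds in every characteristic. Our question itself remains open in characteristic zero; Appendix~\ref{sec: further} records what the method gives there.

\section{Circuits, Matrix Identities, and Euclidean Prices}\label{sec: prelims}

Since $\K$ is infinite, an identity of $M_n(\K)$ remains one over any extension field. So we assume from now on that $\K$ is algebraically closed. We write $\free{X}_d$ for the homogeneous polynomials of degree $d$ and $\log$ for the logarithm to base $2$. For $x\geq1$, put
\[
\lambda(x):=\sqrt{\log(4x)\,\log\log(4x)}.
\]
The symbols $c_1,c_2,\dotsc$ denote positive absolute constants.

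\subsection{Noncommutative circuits}\label{sec: circuits}

A \emph{circuit} of size $s$ is a sequence of $s$ elements of $\free{X}$, its \emph{gates}, each of which is a scalar, a variable, or the sum or product of two earlier gates. It computes its last gate. We work with a variant of circuit size that allows passage to limits.

\subsubsection{Quadratic spaces}

Call a finite dimensional graded subspace $G=\bigoplus_{e\geq1}G_e$ of $\free{X}$ \emph{quadratic} if
\begin{equation}\label{eq: quadratic}
G_e\subseteq\sum_{0<i<e}G_i\,G_{e-i}\qquad(e\geq2).
\end{equation}

\begin{defi}
Given $f\in\free{X}_d$ with $d\geq1$, let $\bL(f)$ be the least $s$ such that $f$ lies in the Zariski closure of the union of the spaces $G_d$, where $G$ runs over the quadratic spaces of dimension at most $s$.
\end{defi}

Thus $\{f\in\free{X}_d\mid\bL(f)\leq s\}$ is a closed cone. The next lemma is the usual homogenization of circuits.

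\begin{lemm}\label{th: homogenize}
If $f$ has a circuit of size $s$, then its homogeneous component $f_d$ of degree $d\geq1$ satisfies $\bL(f_d)\leq sd$.
\end{lemm}

\begin{proof}
Let $G$ be spanned by the components of degrees $1,\dotsc,d$ of the gates. We check \eqref{eq: quadratic} by induction along the circuit. Only a product gate $gh$ needs comment. Its component of degree $e\geq2$ is $\sum_{i=0}^e g_ih_{e-i}$. The two extreme terms are scalar multiples of $h_e$ and $g_e$, to which induction applies, and the other terms have the required form.
\end{proof}

\subsubsection{Substitutions}

Let $Y$ be a second set of variables. For $1\leq i\leq d$, let $\phi_i$ assign to each $x\in X$ an $n\times n$ matrix whose entries are polynomials of degree at most $1$ in $\free{Y}$. Given $f=\sum_w f_w\,w\in\free{X}_d$, put
\[
f^\phi:=\sum_{w=w_1\dotsb w_d}f_w\,\phi_1(w_1)\dotsb\phi_d(w_d).
\]

\begin{lemm}\label{th: substitute}
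If $h$ is a homogeneous component of positive degree of a linear combination of the entries of $f^\phi$, then $\bL(h)\leq d^2n^2\,\bL(f)$.
\end{lemm}

\begin{proof}
The map $f\mapsto h$ is linear, so it suffices to treat the case where $f$ belongs to a quadratic space $G$, with $\dim G$ in place of $\bL(f)$. For $g\in G_a$ and $0\leq i\leq d-a$, let $g^{(i)}$ be the matrix obtained from $g$ using $\phi_{i+1},\dotsc,\phi_{i+a}$. Let $G'$ be spanned by the components of positive degree of the entries of all these matrices. Then $h\in G'$ and $\dim G'\leq d^2n^2\dim G$.

We check \eqref{eq: quadratic} for $G'$ by induction on $a$. For $a=1$ there are no components of degree $2$ or more. For $a\geq2$, write $g=\sum g'g''$ with $g',g''\in G$ homogeneous. Then $g^{(i)}=\sum (g')^{(i)}(g'')^{(i+\deg g')}$, and we argue as in Lemma~\ref{th: homogenize}.
\end{proof}

\subsection{Matrix identities}\label{sec: N}

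The homogeneous components of an identity are identities, and its constant term is zero. An identity of $M_{n+1}(\K)$ is also one of $M_n(\K)$.

\begin{defi}
For integers $d,s\geq1$, let $N(d,s)$ be the least $n\geq1$ such that $M_n(\K)$ has no nonzero homogeneous identity $f$, in any number of variables, with $\deg f\leq d$ and $\bL(f)\leq s$.
\end{defi}

As $M_n(\K)$ has no nonzero identity of degree less than $2n$, we have
\begin{equation}\label{eq: trivial bound}
N(d,s)\leq\lfloor d/2\rfloor+1\leq d.
\end{equation}

\subsection{Euclidean prices}\label{sec: prices}

\subsubsection{The pricing theorem}

A \emph{placed tensor} is a tensor $T\in V_1\otimes\dotsb\otimes V_r$, with the $V_i$ finite dimensional, together with a point of $\mathbb R^2$ for each factor, called its \emph{site}. Several factors may share a site, and one dimensional factors may be inserted or dropped. For a finite nonempty set $Q\subseteq\mathbb R^2$, put
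\[
\delta(Q):=\sqrt{2\pi}\;\mathbb E\max_{y\in Q}\langle g,y\rangle,
\]
where $g$ is a standard Gaussian vector. If $Q$ is collinear, then $\delta(Q)$ is its diameter. If $Q$ lies in the closed unit disc, then $\delta(Q)\leq\sqrt{2\pi}\,\mathbb E|g|=\pi$.

The following theorem is due to OpenAI. We take the statement from \cite[Theorems 1 and 2]{Raz}; the last item relies on \cite{CHNVZ}.

\begin{theo}[Euclidean pricing]\label{th: pricing}
There is a function $H$ from placed tensors over $\K$ to $\mathbb R_{\geq0}\cup\{-\infty\}$, finite on nonzero tensors, with the following properties.
\begin{enumerate}
\item[(P1)] $H(T\otimes T')=H(T)+H(T')$.
\item[(P2)] Applying a linear map to the tensor product of all the factors at one site does not increase $H$.
\item[(P3)] If $\Delta_r(D):=\sum_{a=0}^{D-1}\mathbf e_a^{\otimes r}$ is placed on a set $Q$ of $r$ distinct sites, then $H(\Delta_r(D))=\delta(Q)\log D$.
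\item[(P4)] If $T_1,\dotsc,T_m$ have the same factors and the same placement, with set of sites $Q$, then $H(\sum_jT_j)\leq\max_jH(T_j)+\delta(Q)\log m$.
\item[(P5)] For fixed factors and placement, each set $\{T\mid H(T)\leq b\}$ is Zariski closed.
\end{enumerate}
\end{theo}

We call $H(T)$ the \emph{price} of $T$. The tensor $\Delta_2(D)$ is a \emph{wire} of dimension $D$; its price is $\log D$ times the distance between its sites.

\subsubsection{Two consequences}\label{sec: consequences}

First, suppose that the space at each site has a basis whose vectors carry integer weights, and that every nonzero entry of $T$ has total weight at least $0$. Let $T_0$ be the part of weight $0$. Scale each basis vector by the corresponding power of $\eps$. The resulting tensor is polynomial in $\eps$, with value $T_0$ at $\eps=0$. So (P2) and (P5) give $H(T_0)\leq H(T)$. We call $T_0$ a \emph{degeneration} of $T$.

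Second, suppose $T\in(\K^D)^{\otimes r}$ has sites $y_1,\dotsc,y_r$, and let $u$ be any other point. Then $T$ is obtained from the wires joining $u$ to the $y_i$ by applying a linear form at $u$. Hence
\begin{equation}\label{eq: star}
H(T)\leq\sum_i|y_i-u|\,\log D.
\end{equation}

\section{Chromatic Number of Polynomials}\label{sec: colorings}

Fix $e,\nu\geq1$, and let $P\in\K[t_0,\dotsc,t_e]$ be a nonzero commutative polynomial, where each $t_i$ is a tuple of $\nu$ variables. We refer to $0,\dotsc,e$ as \emph{vertices} and to the points of $\K^\nu$ as \emph{colors}. So $P$ is a function on colorings of the vertices.

A partition of the vertices is \emph{admissible} if $P$ is nonzero at some coloring that is constant on each class. The partition into singletons is admissible, and so is any refinement of an admissible partition. The \emph{chromatic number} $\chi(P)$ is the least number of classes in an admissible partition.

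\begin{exam}
If $\nu=1$ and $P=\prod(t_i-t_j)$, the product being over the edges of a graph, then $\chi(P)$ is the chromatic number of that graph.
\end{exam}

To a \emph{palette} $\tau=(\tau_1,\dotsc,\tau_q)$ of colors we attach the noncommutative polynomial
\begin{equation}\label{eq: path polynomial}
P^\tau:=\sum_{1\leq i_0,\dotsc,i_e\leq q}P(\tau_{i_0},\dotsc,\tau_{i_e})\;y_{i_0i_1}y_{i_1i_2}\dotsb y_{i_{e-1}i_e}
\end{equation}
in $q^2$ variables. Distinct sequences $(i_0,\dotsc,i_e)$ give distinct words, so $P^\tau\neq0$ for some palette of $\chi(P)$ colors. For $S\geq1$, say that $P$ has \emph{cost at most $S$} if $\bL(P^\tau)\leq S$ for every palette of at most $2e+2$ colors.

\begin{theo}\label{th: coloring}
If $P\neq0$ has cost at most $S$, then $\chi(P)\leq2^{c_1\lambda(e)}\log^2(2S)$.
\end{theo}

Section~\ref{sec: crossed} exhibits a pattern of zeros that $P$ cannot have. Section~\ref{sec: conflicts} contains a counting lemma on set systems. In Section~\ref{sec: merging} we combine the two to merge many classes at once, and Section~\ref{sec: coloring proof} completes the proof. Throughout, $P$ has cost at most $S$, and
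\[
M:=50,\qquad C:=8M+4.
\]

\subsection{Crossed tensors}\label{sec: crossed}

Let $D=2^w$ with $w\geq1$. Write the entries of $T\in(\K^D)^{\otimes2M}$ as $T(a,a')$, with $a,a'\in\{0,\dotsc,D-1\}^M$. Say that $T$ is \emph{crossed} if
\begin{itemize}
\item $T(a,a')=0$ unless $a_g\leq a'_g$ for all $g$, and
\item $T(a,a)\neq0$ for at least half of the tuples $a$.
\end{itemize}
Place the $2M$ factors, in order, at equally spaced points $y_1,\dotsc,y_{2M}$ of the unit circle. Then $a_g$ sits at $y_g$ and $a'_g$ sits at $-y_g$.

Raz \cite{Raz} uses this placement for a product of $M$ wires. We must allow unknown coefficients and missing entries. The coefficients are removed by Strassen's quadratic weights \cite{Str}, in the spirit of \cite{CU}. The missing entries are filled in by random translates, much as in \cite{DWZ}.

\begin{lemm}\label{th: lower price}
If $T$ is crossed, then $H(T)\geq2Mw-M-\pi\log(Mw+1)$.
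\end{lemm}

\begin{proof}
Put $W=\{a\mid T(a,a)\neq0\}$.
\smallskip

\emph{(i): Passing to the diagonal.} The weight $\sum_g(a'_g-a_g)$ degenerates $T$ to the tensor $T_0$ that keeps only the entries $T(a,a)$.
\smallskip

\emph{(ii): Removing the coefficients.} For each $g$, adjoin to $T_0$ a wire of dimension $D$ from $y_g$ to the origin, with label $b_g$, and a wire of dimension $2D$ from the origin to $-y_g$, with label $b'_g$. This raises the price by $M(2w+1)$. In the identity
\[
(a_g+b_g-b'_g)^2=(a_g^2+2a_gb_g)+(b_g^2-2b_gb'_g)+\bigl((b'_g)^2-2a_gb'_g\bigr),
\]
the three brackets depend only on the labels at $y_g$, at $0$ and at $-y_g$, respectively. So we may degenerate to the entries satisfying $b'_g=a_g+b_g$ for all $g$. Now each of these three sites determines the pair $(a_g,b_g)$. In particular the origin determines $a$, and we may divide there by $T(a,a)$. After relabeling we obtain
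\[
U_W:=\sum_{a\in W}\sum_b\;\bigotimes_{g=1}^M\mathbf e_{(a_g,b_g)}^{\otimes3},
\qquad\hbox{with}\qquad H(U_W)\leq H(T)+M(2w+1).
\]

\emph{(iii): Filling in the missing entries.} Let $U$ be the same sum taken over all $a$. It is a product of $M$ copies of $\Delta_3(D^2)$, each placed along a diameter, so $H(U)=4Mw$. A random translate of $W$ in $(\mathbb Z/D)^M$ misses a given point with probability at most $1/2$. As there are $2^{Mw}$ points, some $Mw+1$ translates cover them all. Hence $U$ is a sum of $Mw+1$ tensors, each obtained from $U_W$ by permuting bases and applying a projection at the origin. By (P2) and (P4),
\[
4Mw\leq H(U_W)+\pi\log(Mw+1).
\]
Combine this with (ii).
\end{proof}

Let $B_1<\dotsb<B_{2M}$ be disjoint nonempty intervals of vertices. Suppose that to each $(a_1,\dotsc,a_{2M})\in\{0,\dotsc,D-1\}^{2M}$ we assign a coloring, always from one palette of at most $2e+2$ colors. Suppose that the colors in $B_b$ depend only on $a_b$, and that the colors outside the intervals are fixed. The values of $P$ at these colorings form a tensor in $(\K^D)^{\otimes2M}$, which we call a \emph{section} of $P$.

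The next proof adapts the decomposition of Hrube\v s, Wigderson and Yehudayoff \cite{HWY} and its pricing in \cite{Raz}.

\begin{lemm}\label{th: upper price}
If $T$ is a section of $P$, then $H(T)\leq1.84\,Mw+2\pi w+\pi\log(eS)$.
\end{lemm}

\begin{proof}
By \eqref{eq: path polynomial}, the entries of $T$ are the coefficients of certain words in $P^\tau$. The $i$th letter of such a word depends only on the colors of the vertices $i-1$ and $i$. The coefficients of the same words in any homogeneous polynomial $h$ of degree $e$ form a tensor $T(h)$, linear in $h$. By (P5), it suffices to bound $H(T(h))$ when $h$ lies in a quadratic space $G$ of dimension at most $S$.

Mark one vertex in each $B_b$. Call $(i,j]$ \emph{balanced} if it contains more than $2M/3$ and at most $4M/3$ marks. The interval $(0,e]$ contains at least $2M-1$ marks. If an interval with more than $4M/3$ marks is cut in two, then one piece has more than $2M/3$. So repeated use of \eqref{eq: quadratic} gives
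\[
h\in\sum_{(i,j]\text{ balanced}}\free{Y}_i\;G_{j-i}\;\free{Y}_{e-j},
\]
where $Y$ is the set of variables of $P^\tau$. Choosing a homogeneous basis of $G$, we write $h$ as a sum of at most $eS$ polynomials. In each of them, the coefficient of a word is a function of its letters in a balanced interval $(i,j]$ times a function of its other letters.

Fix one of these summands. At most two of the intervals $B_b$ contain $i$ or $j$. Split the corresponding tensor into at most $D^2$ terms, according to the labels of those intervals. Every other $B_b$ lies strictly between $i$ and $j$, or outside $[i,j]$. So each term is a product $T'\otimes T''$, where $T'$ occupies the sites $y_b$ whose marks lie in $(i,j]$ and $T''$ occupies the others.

Each of these two sets of sites is an arc of $r$ consecutive points, with $2M/3\leq r\leq4M/3$. Put $\theta=\pi r/2M\leq2\pi/3$. The centroid $u$ of the arc satisfies
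\[
|u|=\frac{\sin\theta}{r\sin(\pi/2M)}\geq\frac{\sin\theta}{\theta}>0.41.
\]
By the Cauchy--Schwarz inequality, the distances from $u$ to the points of the arc sum to at most $r\sqrt{1-|u|^2}\leq0.92\,r$. Then \eqref{eq: star} and (P1) give $H(T'\otimes T'')\leq1.84\,Mw$. There are at most $eSD^2$ terms in all, and (P4) finishes the proof.
\end{proof}

\begin{coro}\label{th: no crossing}
If $P$ has a crossed section with $D=2^w$, then $w\leq c_2\log(2eS)$.
\end{coro}

\begin{proof}
The two lemmas give $(8-2\pi)w\leq50+\pi\log(50w+1)+\pi\log(eS)$.
\end{proof}

\subsection{Conflicts in hereditary families}\label{sec: conflicts}

Let $\mathcal I$ be a family of subsets of a finite ordered set, closed under taking subsets. Given $Z\in\mathcal I$, a pair of distinct elements $i,j\notin Z$ is a \emph{conflict at $Z$} if
\[
Z\cup\{i\}\in\mathcal I,\qquad Z\cup\{j\}\in\mathcal I,\qquad Z\cup\{i,j\}\notin\mathcal I.
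\]
An \emph{$M$-crossing} is a list of pairs $\{i_g,i_{g+M}\}$, $1\leq g\leq M$, with $i_1<\dotsb<i_{2M}$. By a theorem of Capoyleas and Pach \cite{CP}, a graph on $\mu$ ordered vertices with no $M$-crossing has at most $2(M-1)\mu$ edges.

\begin{lemm}\label{th: conflicts}
Suppose that the ground set has $\mu\geq1$ elements, that $\mathcal I$ contains all singletons, and that every member of $\mathcal I$ has fewer than $\mu/C$ elements. Then there are a size $\ell$ occurring in $\mathcal I$ and an $M$-crossing, each pair of which is a conflict at a fraction at least $1/\mu$ of the $\ell$-element members of $\mathcal I$.
\end{lemm}

\begin{proof}
Let $\kappa_\ell$ count the $\ell$-element members, and let $h$ be the largest size of a member, so $1\leq h<\mu/C$. For $\ell\leq h$, choose an $\ell$-element member $Z$ uniformly at random. The expected number of elements that can be added to $Z$ within $\mathcal I$ is $\rho_\ell:=(\ell+1)\kappa_{\ell+1}/\kappa_\ell$. Note that $\rho_0=\mu$ and $\rho_h=0$.

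Let $\ell<h$. By convexity, the expected number of ordered pairs of distinct elements that can be added separately is at least $\rho_\ell(\rho_\ell-1)$. The expected number that can be added together is $(\ell+1)(\ell+2)\kappa_{\ell+2}/\kappa_\ell=\rho_\ell\rho_{\ell+1}$. So the expected number of conflicts at $Z$ is at least $\frac12\bigl(\rho_\ell(\rho_\ell-\rho_{\ell+1})-\mu\bigr)$. Since
\[
\sum_{\ell<h}\rho_\ell(\rho_\ell-\rho_{\ell+1})\geq\frac12\sum_{\ell<h}(\rho_\ell^2-\rho_{\ell+1}^2)=\frac{\mu^2}2,
\]
this expectation exceeds $(C/4-1/2)\mu$ for some $\ell$. The pairs that are conflicts with probability less than $1/\mu$ contribute at most $\mu/2$. So there are more than $(C/4-1)\mu=2M\mu$ other pairs, and they contain an $M$-crossing.
\end{proof}

\subsection{Merging classes}\label{sec: merging}

Let $\Pi$ be an admissible partition, let $m\geq2$, and fix at most $m$ disjoint intervals of vertices. A \emph{column} is a nonempty set of classes of $\Pi$, each contained in one of the intervals, no two in the same interval. The intervals order the classes in a column. Put
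\[
w:=\lfloor c_2\log(2eS)\rfloor+1,\qquad u:=Mw,\qquad E:=34\,m^{2M+4}u^2.
\]

\begin{prop}\label{th: merging}
Given pairwise disjoint columns, one can choose in all but at most $E$ of them a subset containing at least a fraction $1/C$ of the column, so that merging each chosen subset into a single class leaves the partition admissible.
\end{prop}

\begin{proof}
Make such merges one column at a time, for as long as some untreated column allows it. Rename the resulting partition $\Pi$, and let $R$ be the set of untreated columns. We assume $|R|>E$ and construct a crossed section with $D=2^w$, contrary to Corollary~\ref{th: no crossing}.
\smallskip

\emph{(i): A stable assignment.} An \emph{assignment} $\sigma$ picks a subset of each column in some set $\dom\sigma\subseteq R$. It is \emph{admissible} if merging each of these subsets turns $\Pi$ into an admissible partition. (Merging a subset with at most one element does nothing.) For $\sigma$ admissible and $r\in R\setminus\dom\sigma$, let $\mathcal I(r,\sigma)$ be the family of subsets of $r$ by which $\sigma$ may be extended admissibly. This family satisfies the hypotheses of Lemma~\ref{th: conflicts}, since $r$ is untreated. It can only shrink when $\sigma$ is extended.

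Let $\kappa_\ell(r,\sigma)$ count its $\ell$-element members, and put
\[
\varphi(r,\sigma):=\sum_{\ell=0}^m\ln\bigl(1+\kappa_\ell(r,\sigma)\bigr),
\qquad\hbox{so that}\quad 0\leq\varphi(r,\sigma)\leq2m^2.
\]
Fix an admissible $\sigma$ minimizing
\[
4m^2\,|\dom\sigma|+\sum_{r\in R\setminus\dom\sigma}\varphi(r,\sigma).
\]
Comparison with the empty assignment gives $|\dom\sigma|\leq|R|/2$. Moreover, if an admissible $\sigma'$ extends $\sigma$ by at most $u$ columns, then minimality gives
\begin{equation}\label{eq: stable}
\sum_{r\in R\setminus\dom\sigma'}\bigl(\varphi(r,\sigma)-\varphi(r,\sigma')\bigr)\leq4m^2u.
\end{equation}

\emph{(ii): A common crossing.} For each $r\in R\setminus\dom\sigma$, Lemma~\ref{th: conflicts} applied to $\mathcal I(r,\sigma)$ yields a size $\ell(r)$ and an $M$-crossing in $r$. There are at most $m^{2M}$ possibilities for the intervals containing its classes. So there are intervals $B_1<\dotsb<B_{2M}$ and a set $R'$ of at least $17m^4u^2$ of these columns such that, for every $r\in R'$, the $g$th pair of the crossing has its \emph{left class} in $B_g$ and its \emph{right class} in $B_{g+M}$.
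\smallskip

\emph{(iii): A random extension.} Divide the indices $1,\dotsc,u$ into $M$ groups of size $w$, and let $g(j)$ be the group of $j$. For $j=1,\dotsc,u$ in turn, choose uniformly at random:
\begin{itemize}
\item a column $r_j\in R'$ not chosen before;
\item a member $Z_j$ of $\mathcal I(r_j,\sigma)$, of size $\ell(r_j)$, at which the $g(j)$th pair of $r_j$ is a conflict;
\item one of the two sides, left or right.
\end{itemize}
Let $Z_j^+$ be $Z_j$ together with the class on the chosen side of that pair. Let $\sigma_j$ extend $\sigma$ by $Z_1^+,\dotsc,Z_j^+$. We claim that $\sigma_u$ is admissible with probability at least $1/2$.

Condition on the first $j-1$ steps, and suppose that $\sigma'=\sigma_{j-1}$ is admissible. Condition also on $r_j=r$ and on the side. Write $\ell=\ell(r)$, $\kappa=\kappa_{\ell+1}(r,\sigma)$ and $\kappa'=\kappa_{\ell+1}(r,\sigma')$. Then $Z_j^+$ is uniformly distributed over some $(\ell+1)$-element members of $\mathcal I(r,\sigma)$, whose number is at least $\kappa_\ell(r,\sigma)/m\geq\kappa/m^2$. Hence $\sigma_j$ fails to be admissible with probability at most
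\[
m^2\,\frac{\kappa-\kappa'}{\kappa}\leq2m^2\ln\frac{1+\kappa}{1+\kappa'}\leq2m^2\bigl(\varphi(r,\sigma)-\varphi(r,\sigma')\bigr).
\]
Now average over $r$, which has at least $16m^4u^2$ possible values. By \eqref{eq: stable}, the first failure occurs at step $j$ with probability at most $8m^4u/(16m^4u^2)=1/(2u)$. Summing over $j$ proves the claim.

The sides are independent of the other choices. So we may fix the $r_j$ and $Z_j$ in such a way that $\sigma_u$ is admissible for at least half of the $2^u$ choices of sides.
\smallskip

\emph{(iv): The section.} Give each class of the partition defined by $\Pi$ and $\sigma$ a color of its own, and take $u$ further colors $\gamma_1,\dotsc,\gamma_u$. This makes at most $2e+2$ colors, because the columns are disjoint and so $u\leq e+1$. Identify $a,a'\in\{0,\dotsc,2^w-1\}^M$ with strings of $u$ bits, the bits in group $g$ being the binary digits of $a_g$ and of $a'_g$. Given $(a,a')$, recolor with $\gamma_j$:
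\begin{itemize}
\item the classes in $Z_j$;
\item the left class of the $g(j)$th pair of $r_j$, if the $j$th bit of $a$ is $1$;
\item the right class of that pair, if the $j$th bit of $a'$ is $0$.
\end{itemize}
The resulting values $T(a,a')$ of $P$ form a section on the intervals $B_1,\dotsc,B_{2M}$.

If both classes of a pair receive $\gamma_j$, then $T(a,a')=0$, since the pair is a conflict at $Z_j$. So $T(a,a')\neq0$ forces each bit of $a$ to be at most the corresponding bit of $a'$, whence $a_g\leq a'_g$ for all $g$. If $a=a'$, then exactly one class of each pair receives $\gamma_j$, which amounts to a choice of sides. By (iii), at least half of the entries $T(a,a)$ are nonzero polynomials in the colors. Choose colors at which none of these polynomials vanishes. Then $T$ is crossed.
\end{proof}

\subsection{Coloring one scale at a time}\label{sec: coloring proof}

\begin{proof}[Proof of Theorem~\ref{th: coloring}]
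Put $m=2^{\lceil\lambda(e)\rceil}$ and $J=\lceil C\ln m\rceil+1$, so that $m(1-1/C)^J<1$. An \emph{interval of level $i$} is a nonempty set of vertices of the form $[jm^i,(j+1)m^i)\cap[0,e]$. Define $q_0=1$ and $q_{i+1}=J(q_i+mE)$. We show by induction that there is an admissible partition in which every interval of level $i$ is a union of at most $q_i$ classes. For $i=0$, take singletons.

Given such a partition for $i$, treat the intervals of level $i+1$ one after another. Each consists of at most $m$ intervals of level $i$, so its classes may be arranged in at most $q_i$ disjoint columns. Apply Proposition~\ref{th: merging}. Set aside the classes formed from the chosen subsets, and also all classes in the exceptional columns; these number at most $q_i+mE$. Repeat with what is left of the other columns. Each round multiplies the size of every remaining column by at most $1-1/C$, so nothing is left after $J$ rounds. The interval is now a union of at most $q_{i+1}$ classes, which completes the induction.

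For $h=\lceil\log(e+1)/\log m\rceil$ there is only one interval of level $h$. Therefore
\[
\chi(P)\leq q_h\leq J^h(1+2mE).
\]
Finally, $\log J=O(\log\log4e)$ and $h\leq1+\log(4e)/\lambda(e)$, so $J^h=2^{O(\lambda(e))}$. Likewise $mE\leq2^{O(\lambda(e))}\log^2(2S)$.
\end{proof}

\section{Applications to Matrix Identities}\label{sec: identities}

In this section $\K$ has characteristic $p>0$.

\begin{theo}\label{th: main}
Suppose that $M_n(\K)$ has a nonzero identity of degree at most $d$ that is computed by a circuit of size $s$. Then, for every integer $j\geq1$,
\[
n\leq d^{1/2^j}\cdot2^{c_3\lambda(d)}\cdot\bigl(p\log(4sd)\bigr)^{c_3j}.
\]
\end{theo}

Only the degree of the output is bounded here. The other gates may have any degree, and the number of variables is arbitrary.

\subsection{Lower bounds and identity testing}

\begin{coro}\label{th: exponential}
For each $a\geq1$ there is $\theta>0$ with the following property. For all $n$ large enough in terms of $a$ and $p$, every nonzero identity of $M_n(\K)$ of degree at most $n^a$ requires circuits of size at least $2^{n^\theta}$.
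\end{coro}

\begin{proof}
Take $d=\lfloor n^a\rfloor$ and $j=\lceil\log 2a\rceil$. The first factor in Theorem~\ref{th: main} is at most $\sqrt n$ and the second is $n^{o(1)}$. So $p\log(4sd)\geq n^{1/(3c_3j)}$ for large $n$, and $\theta=1/(4c_3j)$ will do.
\end{proof}

\begin{coro}\label{th: testing}
Fix $p$. A nonzero polynomial whose degree and circuit size are at most $s$ is nonzero on some matrices of dimension $2^{O(\lambda(s))}$. Consequently, if it is an identity of $M_n(\K)$, then $s\geq n^{\Omega(\log n/\log\log n)}$.
\end{coro}

\begin{proof}
Take $d=s$ and $j=\lceil\log\log4s\rceil$. The first factor in Theorem~\ref{th: main} is at most $2$, and the logarithm of the third is $O((\log\log4s)^2)=O(\lambda(s))$. The second assertion follows by solving $\log n=O(\lambda(s))$ for $s$.
\end{proof}

\begin{rema}
Draw the entries of such matrices at random from a subset of $\K$ with $2s$ elements. By the Schwartz--Zippel lemma, the value is nonzero with probability at least $1/2$. This is the test of \cite{BW}, now in dimension $s^{o(1)}$.
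\end{rema}

\subsection{From degree $d$ to degree $\sqrt d$}

Theorem~\ref{th: main} follows by iterating one inequality for the function $N$ of Section~\ref{sec: N}.

\begin{lemm}\label{th: key}
Put $s'=16p^2d^4s$. Then
\[
N(d,s)\leq p\cdot2^{c_1\lambda(d)}\log^2(2s')\cdot N\bigl(\lfloor\sqrt d\rfloor,s'\bigr).
\]
\end{lemm}

\begin{proof}[Proof of Theorem~\ref{th: main}]
Passing to a nonzero homogeneous component and using Lemma~\ref{th: homogenize}, we have $n<N(d,sd)$. Put $d_0=d$, $s_0=sd$, $d_{i+1}=\lfloor\sqrt{d_i}\rfloor$ and $s_{i+1}=16p^2d_i^4s_i$. Let $h=\min(j,\lceil\log\log4d\rceil)$. Then $d_h\leq d^{1/2^j}$, because $d_h=1$ when $h<j$. Lemma~\ref{th: key} and \eqref{eq: trivial bound} give
\[
n\leq d_h\prod_{i<h}\Bigl(p\cdot2^{c_1\lambda(d_i)}\log^2(2s_h)\Bigr).
\]
Here $s_h\leq(16p^2)^hd^9s$, so $\log(2s_h)=O(p\log(4sd))$. Also
\[
\sum_{i<h}\lambda(d_i)\leq\sqrt{\log\log4d}\;\sum_{i<h}\bigl(\sqrt2+2^{-i/2}\sqrt{\log d}\,\bigr)=O(\lambda(d)).
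\]
The implied constants are absolute, and the theorem follows.
\end{proof}

\subsubsection{Generic matrices with scalar leading terms}\label{sec: weyl}

We use the classical fact that the Weyl algebra has finite dimensional representations in characteristic $p$ (see \cite{Rev}). On $\K[v]/(v^p)$, let $U$ be multiplication by $v$ and let $V=d/dv$. Then $VU-UV=1$. Every nonzero invariant subspace contains $1$, and so is the whole space. By Burnside's theorem, the products $U^iV^j$ with $0\leq i,j<p$ span $M_p(\K)$.

Let $n=p^a$ with $a\geq0$. Let $U_i,V_i\in M_n(\K)$ act as $U,V$ on the $i$th factor of $(\K^p)^{\otimes a}$. With commuting variables $\alpha_i,\beta_i,\eps$, put
\[
\widehat\alpha_i:=\alpha_i+\eps U_i,\qquad\widehat\beta_i:=\beta_i+\eps V_i.
\]
These matrices commute with one another, except that
\begin{equation}\label{eq: weyl}
\widehat\beta_i\widehat\alpha_i-\widehat\alpha_i\widehat\beta_i=\eps^2.
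\end{equation}
For $x\in X$ and $I,J\in\{0,\dotsc,p-1\}^a$, take further commuting variables $\xi_{x,I,J}$ and $z_x$. Let $t$ denote the tuple $(\alpha,\beta,\xi,z)$, and define
\[
A_x(t):=\sum_{I,J}\xi_{x,I,J}\;\widehat\alpha^{\,I}\widehat\beta^{\,J}.
\]
When $\eps=1$ and $\alpha=\beta=0$, the matrices $A_x(t)$ run over all tuples in $M_n(\K)^X$ as $\xi$ varies. For a word $w$, let $A_w(t)$ be the corresponding product of these matrices.

Given $f=\sum_wf_w\,w\in\free{X}_d$ and $e\geq1$, take independent copies $t_0,\dotsc,t_e$ of $t$. Write $z_x^{(i)}$ for the copy of $z_x$ in $t_i$. Define an element of $M_n(\K)^{\otimes(e+1)}[\eps,t_0,\dotsc,t_e]$ by
\begin{equation}\label{eq: F}
F:=\sum_wf_w\sum_{w=w_0x_1w_1\dotsb x_ew_e}z^{(0)}_{x_1}\dotsb z^{(e-1)}_{x_e}\;A_{w_0}(t_0)\otimes\dotsb\otimes A_{w_e}(t_e).
\end{equation}
The inner sum is over all factorizations in which the $x_i$ are letters and the $w_i$ are possibly empty words.

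\begin{prop}\label{th: transfer}
Suppose $F\neq0$. Then there is a nonzero $P\in\K[t_0,\dotsc,t_e]$ such that, for every palette $\tau$ of $q$ colors:
\begin{enumerate}
\item[(a)] $\bL(P^\tau)\leq d^2q^2n^2\,\bL(f)$;
\item[(b)] if $f$ is an identity of $M_{qn}(\K)$, then $P^\tau$ is an identity of $M_n(\K)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $Q\in\K[t_0,\dotsc,t_e]$, define $\widehat Q$ by replacing each monomial $\alpha^I\beta^J$ in the variables of $t_i$ by $\widehat\alpha^{\,I}\widehat\beta^{\,J}$ in the $i$th tensor factor. Modulo $\eps$, we have $\widehat Q\equiv Q\cdot1\otimes\dotsb\otimes1$. Reordering the products in \eqref{eq: F} by means of \eqref{eq: weyl}, we may write $F=\sum_l\eps^{2l}\widehat{P_l}$ with $P_l\in\K[t_0,\dotsc,t_e]$. Let $l$ be least with $P_l\neq0$, and put $P=P_l$. Then
\begin{equation}\label{eq: leading}
F\equiv\eps^{2l}\,P\cdot1\otimes\dotsb\otimes1\pmod{\eps^{2l+1}}.
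\end{equation}

Let $Y_{ij}$, for $1\leq i,j\leq q$, be $n\times n$ matrices. Substitute for $x\in X$ the $q\times q$ block matrix whose $(i,j)$ block is
\[
\delta_{ij}\,A_x(\tau_i)+z_x(\tau_i)\,Y_{ij},
\]
where $\delta_{ij}$ is the Kronecker symbol and $z_x(\tau_i)$ is the $z_x$-coordinate of $\tau_i$. Sum all the blocks of the value of $f$, and let $R_\eps(Y)$ be the part of degree $e$ in the $Y_{ij}$. Expanding the products, we see that $R_\eps(Y)$ is the sum, over all $i_0,\dotsc,i_e$, of the image of $F(\tau_{i_0},\dotsc,\tau_{i_e})$ under
\[
b_0\otimes\dotsb\otimes b_e\longmapsto b_0\,Y_{i_0i_1}\,b_1\dotsb Y_{i_{e-1}i_e}\,b_e.
\]
By \eqref{eq: leading}, $\eps^{-2l}R_\eps(Y)$ is a polynomial in $\eps$ whose value at $\eps=0$ is $P^\tau(Y)$.

If $f$ is an identity of $M_{qn}(\K)$, then $R_\eps(Y)=0$ for all $\eps\in\K$ and all $Y_{ij}\in M_n(\K)$. This proves (b).

For (a), let $Y_{ij}$ be the noncommuting variable $y_{ij}$ times the identity matrix. For each nonzero $\eps\in\K$, Lemma~\ref{th: substitute} bounds $\bL$ of the $(1,1)$ entry of $\eps^{-2l}R_\eps(Y)$ by $d^2(qn)^2\bL(f)$. This is a closed condition, so it persists at $\eps=0$, where the entry is $P^\tau$.
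\end{proof}

\subsubsection{Proof of the recursive bound}

It remains to arrange that $F\neq0$.

\begin{lemm}\label{th: F nonzero}
Let $f\in\free{X}_d$ be nonzero with $\bL(f)\leq s$, and let $e=\lfloor\sqrt d\rfloor$. If $n$ is a power of $p$ with $n\geq N(e,d^2n^2s)$, then $F\neq0$.
\end{lemm}

\begin{proof}
Since $e\leq d\leq e+e(e+1)$, a word in the support of $f$ may be factored as $w_0x_1w_1\dotsb x_ew_e$, with each $w_i$ of length $\ell_i\leq e$. Fix these lengths and the letters $x_i$. The coefficients in $f$ of all words of this shape form a nonzero tensor
\[
g\in\free{X}_{\ell_0}\otimes\dotsb\otimes\free{X}_{\ell_e}.
\]

An \emph{entry functional} on $\free{X}_\ell$ evaluates a polynomial at a tuple in $M_n(\K)^X$ and returns one entry. We choose entry functionals on the factors $0,1,\dotsc,e$ in turn, keeping the contraction of $g$ nonzero. Suppose this has been done for the factors before the $i$th. If $\ell_i=0$, take the $(1,1)$ entry. Otherwise, extract the coefficient of a suitable word in each later factor, so as to obtain a nonzero $h\in\free{X}_{\ell_i}$.

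The polynomial $h$ is an entry of some $f^\phi$, as in Lemma~\ref{th: substitute}. Indeed, at the positions of an earlier factor, use the tuple chosen for it. At those of the $i$th factor, use $x\mapsto x\cdot1$. At those of a later factor, send the prescribed letter to $1$ and the other letters to $0$. At the position of each $x_j$, send $x_j$ to the matrix unit joining the entries selected on its two sides, and the other letters to $0$. Thus $\bL(h)\leq d^2n^2s$. By the hypothesis on $n$, some entry functional is nonzero on $h$, and the induction continues.

So $g$ is nonzero when its factors are evaluated at independent generic tuples of $n\times n$ matrices. This value occurs in $F$. To see it, set $\eps=1$ and all copies of $\alpha,\beta$ to $0$, take the coefficient of $z^{(0)}_{x_1}\dotsb z^{(e-1)}_{x_e}$, and take the part that has degree $\ell_i$ in the $i$th copy of $\xi$ for every $i$.
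\end{proof}

\begin{proof}[Proof of Lemma~\ref{th: key}]
Put $N'=N(\lfloor\sqrt d\rfloor,s')$, and let $n$ be the power of $p$ with $N'\leq n<pN'$. By \eqref{eq: trivial bound}, $n\leq p\sqrt d$. Therefore
\begin{equation}\label{eq: sizes}
d^2q^2n^2s\leq s'\qquad\hbox{whenever }q\leq4\sqrt d.
\end{equation}

Let $f\neq0$ be homogeneous, with $1\leq\deg f\leq d$ and $\bL(f)\leq s$, and put $e=\lfloor\sqrt{\deg f}\rfloor$. By \eqref{eq: sizes} with $q=1$, Lemma~\ref{th: F nonzero} applies. Let $P$ be given by Proposition~\ref{th: transfer}. As $2e+2\leq4\sqrt d$, part (a) and \eqref{eq: sizes} show that $P$ has cost at most $s'$.

By Theorem~\ref{th: coloring}, there is a palette $\tau$ of $q=\chi(P)\leq2^{c_1\lambda(d)}\log^2(2s')$ colors with $P^\tau\neq0$. Since $q\leq e+1$, we have $\bL(P^\tau)\leq s'$. Since $\deg P^\tau=e\leq\lfloor\sqrt d\rfloor$ and $n\geq N'$, the polynomial $P^\tau$ is not an identity of $M_n(\K)$. By part (b), $f$ is not an identity of $M_{qn}(\K)$, nor of any larger matrix algebra. As $qn\leq p\cdot2^{c_1\lambda(d)}\log^2(2s')\,N'$, the lemma follows.
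\end{proof}

\appendix
\section{Integer Circuits \& Further Questions}\label{sec: further}

\subsection{Characteristic zero}

Suppose a circuit with integer constants computes an identity $f$ of $M_n(\mathbb Q)$, and let $p$ be a prime that does not divide every coefficient of $f$. The entries of $f$ at generic matrices vanish as polynomials over $\mathbb Z$. So $f$ reduces to a nonzero identity of $M_n(\overline{\mathbb F}_p)$, and the bound of Theorem~\ref{th: main} holds with this $p$. In particular, Corollary~\ref{th: exponential} holds for integer circuits whose output has an odd coefficient.

We have no such result for arbitrary constants. Taking traces shows that \eqref{eq: weyl} has no solution in matrices of characteristic zero when $\eps\neq0$.

\begin{prob}
Does Corollary~\ref{th: exponential} hold over $\mathbb C$?
\end{prob}

\subsection{Sharper bounds}

By \eqref{eq: standard}, the exponent $\theta$ in Corollary~\ref{th: exponential} cannot exceed $1$ once $a>1$. Our $\theta$ is far smaller, and we do not obtain the bound $2^{\Omega(n)}$ conjectured in \cite{BW} for branching programs.

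\begin{prob}
Does every nonzero identity of $M_n(\K)$ of degree $n^{O(1)}$ require circuits of size $2^{\Omega(n)}$?
\end{prob}

\begin{prob}
Can the factor $2^{c_1\lambda(e)}$ in Theorem~\ref{th: coloring} be replaced by a power of $\log 4e$?
\end{prob}

\end{document}
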